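\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Rm}{\mathsf R}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Stochastic geometric wave equations]{Stochastic geometric wave equations with values in generic compact Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact manifold of dimension at least two and let $d\ge3$. For an open and dense set of Riemannian metrics on $M$ we construct global weak solutions of $\mathbf D_t\partial_tu=\sum_{k=1}^d\mathbf D_{x_k}\partial_{x_k}u+f(u,Du)+g(u,Du)\dot W$ for all initial data of locally finite energy. Here $f$ is continuous and of linear growth, $g$ is bounded and Lipschitz, and $W$ is a spatially homogeneous Wiener process with finite spectral measure. The solutions live on a prescribed stochastic basis and are strongly continuous in the local energy space. The result is new also for $f=g=0$. The proof uses an iteration in place of a compactness argument and needs no isometries of the target.
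\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a compact Riemannian manifold. This paper concerns the Cauchy problem for the stochastic geometric wave equation on the Minkowski space $\R^{1+d}$,
\begin{align}
&\mathbf D_t\partial_tu=\sum_{k=1}^d\mathbf D_{x_k}\partial_{x_k}u+f(u,Du)+g(u,Du)\,\dot W,\label{eq1}\\
&(u(0),\partial_tu(0))=(u_0,v_0),\label{eq1i}
\end{align}
where $u$ takes values in $M$, $\mathbf D$ is the covariant derivative along $u$ and $Du=(\partial_tu,\nabla u)$. Brze\'zniak and Ondrej\'at solved it for every compact target when $d=1$, see \cite{BO1,BO2}. In \cite{BO} they proved that global weak solutions exist in every dimension if $M$ is a homogeneous space.

The restriction on the target comes from the deterministic theory. For $f=g=0$, global weak solutions were found by Shatah \cite{Sh} for spheres and by Freire \cite{Fr} for homogeneous spaces. On such targets the Killing fields turn the equation into a system of conservation laws, which is stable under weak convergence. For $d=2$, M\"uller and Struwe \cite{MS} treated all compact targets by means of a weak compactness theorem, see Freire, M\"uller and Struwe \cite{FMS}. For $d\ge3$, existence for general targets is a long-standing problem, recorded as open in the recent paper of Geng and Wang \cite{GW}. We know of no earlier result for arbitrary data, even smooth ones, with $d\ge 3$ and a compact target that is not locally homogeneous.

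We prove existence for all $d\ge3$ and all data of locally finite energy, with homogeneity replaced by a non-degeneracy condition on the curvature at one point. On every compact manifold of dimension at least two, this condition holds for an open and dense set of metrics. It holds, for instance, for every ellipsoid in $\R^3$ with three different axes. We do not reach all targets, we need $g$ to be bounded, and we do not obtain the energy inequality; see Remarks \ref{rem-short} and \ref{rem-energy}.

We regard $M$ as a submanifold of $\R^n$ with second fundamental form $\mathbf S$, so that \eqref{eq1} becomes
\begin{equation}\label{eq2}
\partial_{tt}u=\Delta u+\mathbf S_u(\partial_tu,\partial_tu)-\sum_{k=1}^d\mathbf S_u(\partial_{x_k}u,\partial_{x_k}u)+f(u,Du)+g(u,Du)\,\dot W .
\end{equation}
Concentrations of energy may leave an extra force in a weak limit of approximate solutions. We show that on a generic target they can produce any force, and we use them to cancel the error of an approximate solution step by step.

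Iterations of this kind go back to Nash \cite{Na} and, for evolution equations, to De Lellis and Sz\'ekelyhidi \cite{DS}. In fluid dynamics they were used by Wiedemann \cite{Wi} to prove existence for all data, and by Hofmanov\'a, Zhu and Zhu \cite{HZZ} to obtain probabilistically strong solutions. Qu and Zhang \cite{QZ} applied convex integration to prove non-uniqueness for a quadratic semilinear wave equation. Repeated insertion of concentrated maps appears in Rivi\`ere's construction \cite{Ri} of everywhere discontinuous harmonic maps. The size and spacing of our concentrations are those of Cioranescu and Murat \cite{CM}, and their inner profile is modelled on the self-trapped beams of nonlinear optics \cite{CGT}.

\section{Notation and Conventions}\label{sec:notation}

Throughout, $d\ge3$ and $M\subset\R^n$ is a smooth, compact, connected submanifold without boundary, of dimension $m\ge2$.

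\begin{itemize}
\item $B_R$ is the open ball of radius $R$ centred at $0$. We write $z=(t,x)$ with $t\ge0$, $\partial_0=\partial_t$, $\partial_k=\partial_{x_k}$ and $\Box=\Delta-\partial_t^2$. For a bilinear map $Q$ we put
\[
Q[Du]=\sum_{k=1}^dQ(\partial_ku,\partial_ku)-Q(\partial_tu,\partial_tu).
\]
\item $\mathscr H_\loc=H^1_\loc\oplus L^2_\loc$, and $\mathscr H_\loc(M)$ is the closed subset of pairs $(u,v)$ with $u\in M$ and $v\in T_uM$ almost everywhere.
\item $\mathbb X$ is the space of $u$ with $(u,\partial_tu)\in C(\R_+;\mathscr H_\loc)$. The space $\mathbb L^q=C(\R_+;L^q_\loc)$ has the seminorms $[w]_{q,R}=\sup_{t\le R}\|w(t)\|_{L^q(B_R)}$.
\item $r_M\in(0,\frac14]$ and $P\in C_c^\infty(\R^n;\R^n)$ are such that $P$ is the nearest point projection on the $5r_M$-neighbourhood of $M$. For $p\in M$, $P'(p)$ is the orthogonal projection onto $T_pM$, and $P''(p)=\mathbf S_p$ on $T_pM\times T_pM$.
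\item $\chi:\R\to[0,1]$ is smooth and nondecreasing, with $\chi(0)=0$ and $\chi(1)=1$.
\item $\mathsf T\in C_c^\infty(\R^n;\R^n)$ satisfies $|\mathsf T|\le2$ and $\mathsf T(y)=y$ for $|y|\le1$. We put $\mathsf T_r(y)=r\mathsf T(y/r)$.
\item $N(x)=-1/(4\pi|x|)$ is the fundamental solution of $\Delta$ on $\R^3$.
\item $\varphi_s$ is the geodesic flow on $TM$. The curvature tensor is $\Rm(a,b,c,e)=\langle\Rm(a,b)c,e\rangle$, and the sectional curvature of the plane with orthonormal basis $e_1,e_2$ is $K=\Rm(e_1,e_2,e_2,e_1)$.
\end{itemize}

We use two standard facts without comment. If $w_k$ are uniformly bounded and tend to $0$ in measure, then $w_kv\to0$ in $L^q(B_R)$, $q<\infty$, uniformly for $v$ in compact subsets of $L^q(B_R)$. Composition with a continuous function of linear growth is continuous on $C([0,R];L^1(B_R))$.

\section{The Wiener process}\label{sec:Wiener}

We fix a stochastic basis $(\Omega,\mathscr F,(\mathscr F_t),\mathbb P)$ satisfying the usual conditions and, on it, a spatially homogeneous Wiener process $W$ on $\R^d$ whose spectral measure $\mu$ is finite. Then $W$ is a cylindrical Wiener process on a Hilbert space $H_\mu$ of bounded continuous functions. The only other property that we need is the following one.

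\begin{lemma}[{\cite[Lemma 3.3]{BO}}]\label{lem-HS}
If $B\subset\R^d$ is a Borel set and $\sigma\in L^2(B)$, then multiplication by $\sigma$ is a Hilbert--Schmidt operator from $H_\mu$ to $L^2(B)$, of Hilbert--Schmidt norm at most $c_\mu\|\sigma\|_{L^2(B)}$.
\end{lemma}

\section{The main result}\label{sec-main}

\begin{assumption}\label{ass-fg}
The maps $f$ and $g$ assign a vector of $T_pM$ to each $p\in M$ and $\xi\in(T_pM)^{d+1}$. The map $f$ is continuous and $|f(p,\xi)|\le C(1+|\xi|)$. The map $g$ is bounded, and Lipschitz for the Euclidean distance.
\end{assumption}

\begin{definition}\label{def-sol}
A weak solution of \eqref{eq1}--\eqref{eq1i} is an adapted $M$-valued process $u$ with paths in $\mathbb X$ such that \eqref{eq1i} holds and, for every $\phi\in C_c^\infty(\R^d;\R^n)$, almost surely for all $t\ge0$,
\begin{align*}
\langle\partial_tu(t),\phi\rangle={}&\langle v_0,\phi\rangle+\int_0^t\big\{\langle u,\Delta\phi\rangle+\langle f(u,Du)-\mathbf S_u[Du],\phi\rangle\big\}\,ds\\
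&+\int_0^t\langle g(u,Du)\,dW,\phi\rangle .
\end{align*}
\end{definition}

Such a process is a weak solution in the sense of \cite[Definition 4.3]{BO}. That definition asks less: the paths need only be weakly continuous, and the stochastic basis is part of the solution. The conditions \textbf{M1}--\textbf{M3} below are stated in Section \ref{sec:manifold}. For a surface they say that the modulus of the Gauss curvature has a positive local maximum at which its Hessian has two distinct negative eigenvalues.

\begin{theorem}\label{thm-main}
Let $d\ge3$ and let $f$ and $g$ satisfy Assumption \ref{ass-fg}. Assume that the metric of $M$ satisfies \textbf{M1}--\textbf{M3}; such metrics form an open and dense set in the $C^\infty$ topology. Then, for every $\mathscr F_0$-measurable $\mathscr H_\loc(M)$-valued random variable $(u_0,v_0)$, the problem \eqref{eq1}--\eqref{eq1i} has a weak solution.
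\end{theorem}

\begin{remark}\label{rem-short}
The natural conjecture is that weak solutions exist for every compact target, and we neither prove nor disprove it. Homogeneous spaces do not satisfy \textbf{M1}, so for them one still relies on \cite{BO}. Our class of drifts contains that of \cite{BO} and allows nonlinear dependence on $Du$. Our $g$ may be any Lipschitz vector field on $M$, or a bounded nonlinear function of $Du$. However, the terms of $g$ that are linear in $Du$, which \cite{BO} allows, are not covered.
\end{remark}

In the deterministic case we can say more.

\begin{theorem}\label{thm-det}
Let $d\ge3$, let $M$ satisfy \textbf{M1}--\textbf{M3} and let $f=g=0$.
\begin{itemize}
\item[(i)] If $(u_0,v_0)\in\mathscr H_\loc(M)$ and $E=\|\nabla u_0\|_{L^2}^2+\|v_0\|_{L^2}^2<\infty$, then there is a weak solution with $Du\in C(\R_+;L^2(\R^d))$ and $\sup_t\|Du(t)\|_{L^2}^2\le CE$. The constant $C$ depends only on $M$ and $d$.
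\item[(ii)] Let $Q\subset(0,\infty)\times\R^d$ be open and bounded. Let $\bar u$ be a smooth $M$-valued map that is constant outside a compact subset of $Q$. Then $\bar u$ is the limit in $\mathbb L^2$ of a sequence of weak solutions that equal $\bar u$ outside $Q$ and have uniformly bounded energies.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem-energy}
By (ii), weak solutions are not unique even for constant data, and a weak limit of weak wave maps with bounded energy need not be a wave map. These examples violate the energy inequality. We do not claim that $C=1$ in (i), nor an analogue of the local energy estimate of \cite[Theorem 4.8]{BO}.
\end{remark}

\section{An It\^o formula}\label{sec-ito}

An adapted process $u$ with paths in $\mathbb X$ and values in a Euclidean space will be called an \emph{It\^o wave} with drift $b$ and diffusion $\sigma$ if $b$ and $\sigma$ are adapted, have paths in $\mathbb L^1$ and $\mathbb L^2$ respectively, and
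\[
\partial_{tt}u=\Delta u-b+\sigma\dot W
\]
in the sense of Definition \ref{def-sol}. When $\sigma=0$ this says that $b=\Box u$. The next lemma is a variant of \cite[Lemma 5.1]{BO}.

\begin{lemma}\label{lem-ito}
Let $u$ be an It\^o wave and let $\Psi$ be smooth, with bounded first and second derivatives. Then $\Psi(u)$ is an It\^o wave with drift $\Psi'(u)b+\Psi''(u)[Du]$ and diffusion $\Psi'(u)\sigma$.
\end{lemma}

\begin{proof}
Let $u^k,b^k,\sigma^k$ be mollifications in $x$. For fixed $x$, the process $u^k$ is $C^1$ in $t$ and $\partial_tu^k$ is a semimartingale. Hence the product rule for $\Psi'(u^k)\partial_tu^k$ has no It\^o correction, and it gives the assertion for $u^k$. Pathwise, $(u^k,b^k,\sigma^k)\to(u,b,\sigma)$ in $\mathbb X\times\mathbb L^1\times\mathbb L^2$. So $\Psi(u^k)$, its drift and its diffusion converge in the same spaces. The stochastic integrals converge in probability by Lemma \ref{lem-HS}.
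\end{proof}

If $u$ takes values in $M$ then $u=P(u)$. We may and do therefore assume that $\sigma=P'(u)\sigma$ and $b=P'(u)b+P''(u)[Du]$. The \emph{tension} of $u$ is
\[
\tau(u)=P'(u)b=b-\mathbf S_u[Du].
\]
For a smooth map it is the usual tension field for the Minkowski metric. In particular, $\tau(\gamma\circ\phi)=(\Box\phi)\,\dot\gamma(\phi)$ if $\gamma$ is a geodesic and $\phi$ is a real function.

Let $\Psi(z,p)\in M$ be a smooth function of $z$ and $p\in M$ with bounded derivatives, and let $\tau_z\Psi$ denote its tension for fixed $p$. Put $\omega(z)=\|\Psi(z,\cdot)-\mathrm{id}\|_{C^2(M)}$. Apply Lemma \ref{lem-ito} to the It\^o wave $(z,u)$ and multiply the drift by $P'(\Psi)=P'(u)+O(\omega)$. This gives
\begin{multline}\label{eq-comp}
|\tau(\Psi(z,u))-\tau(u)-(\tau_z\Psi)(z,u)|\\
\le C\omega\big(|\tau(u)|+|Du|^2\big)+C\sum_{k=0}^d\|\partial_k\Psi(z,\cdot)\|_{C^1(M)}|\partial_ku|,
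\end{multline}
where $C$ depends only on $M$ and $d$. The same holds if $\Psi$ depends on $z$ also through a smooth adapted process, since such a process is an It\^o wave.

We shall also need It\^o waves that have a prescribed diffusion and are small.

\begin{lemma}\label{lem-lin}
Let $G$ be adapted with paths in $\mathbb L^2$ and let $0<\eps\le1$. There is an It\^o wave $h$ with diffusion $G$ and a drift $b_h$ such that $h$, $Dh$ and $b_h$ vanish at $t=0$ and the following holds. If $R,\varrho\ge1$, $\mathfrak t\le R$ is a stopping time and
\[
\tn{w}_\varrho=\big(\mathbb E\sup_{t<\mathfrak t}\|w(t)\|_{L^2(B_\varrho)}^4\big)^{1/4},
\]
then
\[
\eps^{-1}\tn{h}_\varrho+\tn{Dh}_\varrho+\eps\tn{b_h}_\varrho\le C_R\,\eps^{1/4}\tn{G}_{\varrho+2\eps}.
\]
\end{lemma}

\begin{proof}
For $j\ge0$ let $h_j$ solve $\partial_{tt}h_j=\Delta h_j+1_{[j\eps,(j+1)\eps]}(t)G\dot W$ with zero data. Put $\chi_j(t)=\chi(j+2-t/\eps)$ and $h=\sum_j\chi_jh_j$. At each time at most two terms are nonzero. The diffusion of $h$ is $G$, and its drift is $b_h=-\sum_j(2\chi_j'\partial_th_j+\chi_j''h_j)$.

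By the finite speed of propagation, in the estimate we may replace $G$ by $0$ outside $[0,\mathfrak t)\times B_{\varrho+2\eps}$. The wave group is unitary on $\dot H^1\oplus L^2$. So the Burkholder inequality and Lemma \ref{lem-HS} give
\[
\mathbb E\sup_t\|Dh_j(t)\|_{L^2}^4\le C\eps^2\tn{G}_{\varrho+2\eps}^4 .
\]
Sum over $j\le R/\eps$, and use that $\|h_j(t)\|_{L^2}\le2\eps\sup_s\|Dh_j(s)\|_{L^2}$ for $t\le(j+2)\eps$.
\end{proof}

\section{The target manifold $M$}\label{sec:manifold}

The sectional curvature $K$ is a smooth function on the compact manifold of all tangent $2$-planes of $M$. Our first hypothesis is the following.
\begin{itemize}
\item[\textbf{M1}] The function $|K|$ has a positive non-degenerate local maximum at a plane $\Pi_0\subset T_{q_0}M$.
\end{itemize}
By the implicit function theorem, for $p$ near $q_0$ there is exactly one plane $\Pi(p)\subset T_pM$ near $\Pi_0$ that is critical for $K$ among the planes of $T_pM$. Let $e_1(p),e_2(p)$ be a smooth orthonormal basis of $\Pi(p)$, and put
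\[
\varsigma=\operatorname{sign}K(\Pi_0),\qquad\kappa(p)=|K(\Pi(p))|,\qquad\mathcal R=\Rm(e_1,e_2),\qquad Z=4\nabla(1/\kappa).
\]
Since $\Pi(p)$ is critical,
\begin{equation}\label{eq-crit}
\mathcal Re_2=\varsigma\kappa e_1,\qquad\mathcal Re_1=-\varsigma\kappa e_2,\qquad(\nabla_e\Rm)(e_1,e_2,e_2,e_1)=\varsigma\langle\nabla\kappa,e\rangle .
\end{equation}
The other two hypotheses are as follows.
\begin{itemize}
\item[\textbf{M2}] The eigenvalues of the Hessian of $\kappa$ at $q_0$ are simple.
\item[\textbf{M3}] At $q_0$, the operator norm of $\mathcal R$ is less than $\frac32\kappa$.
\end{itemize}
The Hessian in \textbf{M2} is negative definite by \textbf{M1}.

\begin{remark}
If $m\le3$, then \textbf{M3} follows from \eqref{eq-crit}, because $\mathcal R$ is skew-symmetric. On the ellipsoid $\sum_ix_i^2/a_i^2=1$ with $a_1>a_2>a_3$, the function $K^{-1/2}$ is a constant multiple of $a_1^{-2}+\sum_{i=2,3}a_i^{-2}(a_i^{-2}-a_1^{-2})x_i^2$. Hence \textbf{M1}--\textbf{M3} hold with $q_0=(a_1,0,0)$.
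\end{remark}

\begin{proposition}\label{prop-generic}
The metrics satisfying \textbf{M1}--\textbf{M3} form an open and dense set in the $C^\infty$ topology.
\end{proposition}

\begin{proof}
Openness follows from the implicit function theorem. For density we may start from a metric $\mathsf g$ that is not flat. Let $\Pi_0\subset T_{q_0}M$ be a global maximum point of $|K|$. Berger's inequality \cite{Be} states that
\[
|\Rm(e_1,e_2,e_3,e_4)|\le\tfrac23(\max K-\min K)
\]
for orthonormal $e_1,\dots,e_4$. As $\Pi_0$ is critical, $\mathcal R$ preserves $\Pi_0$ and $\Pi_0^\perp$. Hence $\|\mathcal R\|\le\frac43|K(\Pi_0)|$, and the inequality in \textbf{M3} holds at $\Pi_0$ for all metrics near $\mathsf g$.

Take normal coordinates $x$ at $q_0$ in which $\Pi_0$ is the $(x_1,x_2)$-plane. Let $\mathsf h$ be a symmetric tensor that near $q_0$ equals
\[
-\tfrac\varsigma3(x_1dx_2-x_2dx_1)^2+2(\psi_3+\psi_4)\mathsf g,
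\]
where $\psi_j$ is a homogeneous polynomial of degree $j$. The sectional curvature of $\mathsf g+\eps\mathsf h$ is $K+\eps\dot K+\eps^2K_\eps'$, where $K'_\eps$ is bounded in $C^2$ and is $O(|x|^2)$.

On the planes of $T_{q_0}M$ we have $\varsigma\dot K=(dx_1\wedge dx_2)^2$, evaluated on an orthonormal basis. This function has a non-degenerate maximum at $\Pi_0$. The contribution of $\psi_j$ to $\dot K(\Pi)$ is $-\operatorname{tr}_\Pi\nabla^2\psi_j+O(|x|^3)$, and $\partial_1^2+\partial_2^2$ is surjective on polynomials. So we can choose $\psi_3$ to make $\Pi_0$ a critical point of $\dot K$. We can then use $\psi_4$ to add any quadratic form in $x$ to the $2$-jet of $\dot K$ at $\Pi_0$, and thus make the full Hessian of $\varsigma\dot K$ negative definite. The Hessian of $\varsigma K$ at $\Pi_0$ is nonpositive, so \textbf{M1} holds for $\mathsf g+\eps\mathsf h$ when $\eps>0$ is small.

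In the same way, a further conformal factor $e^{2\psi}$, with $\psi$ a small quartic near $q_0$, adds an arbitrary small quadratic form to the Hessian of $\kappa$. This gives \textbf{M2}.
\end{proof}

\section{Outline of the proof of the main theorem}\label{sec:outline}

From now on the hypotheses of Theorem \ref{thm-main} are in force. An $M$-valued It\^o wave $u$ has two errors,
\[
F(u)=\tau(u)+f(u,Du),\qquad G(u)=\sigma-g(u,Du),
\]
and it solves \eqref{eq2} if both vanish. We call $u$ \emph{admissible} if it satisfies \eqref{eq1i}, $|\sigma|$ is bounded by a deterministic constant, and $F(u)$ vanishes at $t=0$. The theorem is obtained by iterating the following statement.

\begin{proposition}\label{prop-step}
There is a constant $C_0$ with the following property. Let $u$ be admissible with $G(u)=0$, and let $R_*\in\mathbb N$ and $\theta>0$. Then there is an admissible $u'$ with $G(u')=0$ such that, with probability at least $1-\theta$, for $R=1,\dots,R_*$,
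\begin{align*}
[F(u')]_{1,R}&\le\tfrac14[F(u)]_{1,R}+\theta,\\
[u'-u]_{2,R}^2+[Du'-Du]_{2,R}^2&\le C_0[F(u)]_{1,R}+\theta .
\end{align*}
\end{proposition}

To get $u'$ we insert into $u$ many small copies of the following objects. They depend on three space variables, whatever the value of $d$.

\begin{definition}\label{def-block}
A \emph{block} is a smooth map $\Phi:(\R_+\times\R^3)\times M\times[0,1]\to M$ with bounded derivatives of all orders such that $\Phi(z,p,0)=p$ and, for some smooth vector field $X$ and all $x$ outside a fixed ball,
\[
\Phi(z,p,s)=\exp_p\big(sN(x)X(p)\big).
\]
We call $X$ the \emph{flux} of the block, and we define its \emph{cost} by
\[
c(p)=\sup_{t\ge0}\int_{\R^3}|\tau(\Phi(\cdot,p,1))|\,dx .
\]
A vector $a\in T_pM$ is \emph{attainable} if for every $\theta>0$ there is a block with $c(p)+|X(p)-a|<\theta$.
\end{definition}

The tension of a block vanishes outside the fixed ball, so $c$ is continuous. The block $\Phi(z/\lambda,p,s)$ has flux $\lambda X$ and cost $\lambda c$. Hence the attainable vectors at $p$ form a cone.

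\begin{proposition}\label{prop-att}
Every tangent vector of $M$ is attainable.
\end{proposition}

In Section \ref{sec:prepa} we construct a first admissible process and show how to remove the error $G$. We also show there that a dilute array of blocks of density $\rho$ changes the tension by $-\rho X$, up to an error of size $\rho c$. Proposition \ref{prop-att} is proved in Section \ref{sec:blocks}, the only place where \textbf{M1}--\textbf{M3} are used. Section \ref{sec:proof} completes the proof.

\section{Preparation for the proof of the main theorem}\label{sec:prepa}

\subsection{The first approximation}

\begin{lemma}\label{lem-first}
There is an admissible $u$ with $\sigma=0$. In the situation of Theorem \ref{thm-det}(i) it can be chosen so that $(Du,\tau(u))\in C(\R_+;L^2\times L^1)$ and
\[
\sup_t\big(\|Du(t)\|_{L^2}^2+\|\tau(u)(t)\|_{L^1}\big)\le CE .
\]
\end{lemma}

\begin{proof}
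Let the data first be deterministic, and put $r=r_M$. By Lemma \ref{lem-dec} there is $w\in H^1_\loc$ with $|w-u_0|\le r$ and $\Delta w\in L^1_\loc$. Let $h$ solve $\Box h=0$ with data $(u_0-w,v_0)$, and put $U=w+\mathsf T_r(h)$. Then $U\in\mathbb X$ has data $(u_0,v_0)$, $|U-u_0|\le3r$, and
\[
\Box U=\Delta w+\mathsf T_r''(h)[Dh]\in\mathbb L^1 .
\]

Write $-f(u_0,v_0,\nabla u_0)-\Box U(0)=\sum_j\psi_j$ with $\psi_j\in C_c^\infty$, the series converging absolutely in each $L^1(B_R)$. Take $\zeta\in C_c^\infty(\R)$ equal to $s^2/2$ near $0$, and put
\[
V(t,x)=-\sum_jt_j^2\,\zeta(t/t_j)\,\psi_j(x).
\]
If the numbers $t_j>0$ are small enough, then $|V|\le r$, $V\in\mathbb X$ and $\Box V\in\mathbb L^1$. Moreover $V$ has zero data and $\Box V(0)=\sum_j\psi_j$. By Lemma \ref{lem-ito}, $u=P(U+V)$ is admissible.

For data of finite energy and $f=0$, use the bounds in Lemma \ref{lem-dec}, choose the $\psi_j$ with $\sum_j\|\psi_j\|_{L^1}\le2\|\Box U(0)\|_{L^1}$, and decrease the $t_j$. This gives the stated estimate.

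For random data, consider the pairs $(u,\Box u)\in\mathbb X\times\mathbb L^1$ such that $u$ is $M$-valued and $F(u)$ vanishes at $t=0$. They form a closed set, which by the above is mapped continuously onto $\mathscr H_\loc(M)$ by taking initial data. A continuous surjection between Polish spaces has a universally measurable right inverse, by the Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke}. Composing it with $(u_0,v_0)$ gives an $\mathscr F_0$-measurable choice of $u$.
\end{proof}

\subsection{Correction of the diffusion}

\begin{lemma}\label{lem-noise}
Let $u$ be admissible with $|\sigma|\le S$, and let $0<\eta\le r_M$. There is an admissible $\tilde u$, with drift $\tilde b$, such that $G(\tilde u)=0$, $|\tilde u-u|\le C\eta$ and the following holds. Let $R,\Lambda\ge1$, and let $\mathfrak t\le R$ be a stopping time such that, for $t<\mathfrak t$,
\begin{equation}\label{eq-stop}
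\|Du(t)\|_{L^2(B_{R+1})}+\|b(t)\|_{L^1(B_{R+1})}\le\Lambda
\end{equation}
and $\|G(u)(t)\|_{L^2(B_{R+1})}\le\eta$. Then
\[
\mathbb E\sup_{t<\mathfrak t}\big(\|D\tilde u-Du\|_{L^2(B_R)}+\|\tilde b-b\|_{L^1(B_R)}\big)\le C(R,\Lambda,S)\,\eta^{1/4}.
\]
\end{lemma}

\begin{proof}
Put $\eps_k=\eta\lambda^{-k}$ and $r_k=\eps_k^{9/8}$, where $\lambda\ge2$ is fixed below. Let $u^0=u$. Given $u^k$, let $G^k=G(u^k)$, let $h^k$ be given by Lemma \ref{lem-lin} for $-G^k$ and $\eps_k$, and put
\[
u^{k+1}=P\big(u^k+\mathsf T_{r_k}(h^k)\big).
\]
The initial data and the initial value of the drift do not change. The new diffusion is
\[
P'\big(u^k+\mathsf T_{r_k}(h^k)\big)\Big(g(u^k,Du^k)+\big(I-\mathsf T_{r_k}'(h^k)\big)G^k\Big).
\]
As $g$ is bounded, $1+\sup|G^{k+1}|\le C_1(1+\sup|G^k|)$, where $C_1\ge2$ depends only on $M$ and $g$. We take $\lambda=C_1^{16}$. Lemma \ref{lem-ito} gives the pointwise bounds $|u^{k+1}-u^k|\le Cr_k$ and
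\begin{align}
|Du^{k+1}-Du^k|&\le C\big(r_k|Du^k|+|Dh^k|\big),\label{eq-n1}\\
|b^{k+1}-b^k|&\le C\big(r_k|b^k|+r_k|Du^k|^2+|Du^k||Dh^k|+r_k^{-1}|Dh^k|^2+|b_{h^k}|\big),\label{eq-n2}\\
|G^{k+1}|&\le C\big(r_k+r_k|Du^k|+|Dh^k|+r_k^{-1}|h^k||G^k|\big).\label{eq-n3}
\end{align}

Let $\mathfrak t\le R$ satisfy \eqref{eq-stop}. Constants may now depend on $R,\Lambda,S$, but not on $k$ or $\eta$. Put
\[
\varrho_k=R+1-2\sum_{j<k}\eps_j\ge R,\qquad E_k=1+\tn{Du^k}_{\varrho_k},\qquad\gamma_k=\tn{G^k}_{\varrho_k}.
\]
Since $|G^k|\le CC_1^k$, Lemma \ref{lem-lin}, \eqref{eq-n1} and \eqref{eq-n3} yield
\[
E_{k+1}\le(1+Cr_k)E_k+C\eps_k^{1/4}C_1^k,\qquad\gamma_{k+1}\le Cr_kE_k+CC_1^k\eps_k^{1/8}\gamma_k .
\]
We have $C_1^k\eps_k^{1/8}\le2^{-k}$. Hence $E_k\le C$, and $x_k=\gamma_k/\eps_k$ satisfies $x_{k+1}\le C+C2^{-k}x_k$. So $x_k\le C(1+x_0)$, and
\[
\tn{Dh^k}_R+\eps_k\tn{b_{h^k}}_R\le C(1+x_0)\eps_k^{5/4}.
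\]
Insert this into \eqref{eq-n1} and \eqref{eq-n2}, and use the discrete Gronwall inequality for $b^k$. We obtain
\[
\sum_k\mathbb E\sup_{t<\mathfrak t}\big(\|Du^{k+1}-Du^k\|_{L^2(B_R)}+\|b^{k+1}-b^k\|_{L^1(B_R)}\big)\le C(1+x_0)^2\eta^{1/4}.
\]

In all cases $x_0$ is finite. Take for $\mathfrak t$ the minimum of $R$ and the first time at which \eqref{eq-stop} fails, and let $\Lambda\to\infty$ and then $R\to\infty$. It follows that, almost surely, $(u^k,b^k)$ converges in $\mathbb X\times\mathbb L^1$ and $G^k\to0$ in $\mathbb L^2$. The limit $\tilde u$ is an admissible It\^o wave with diffusion $g(\tilde u,D\tilde u)$. Under the additional hypothesis on $G(u)$ we have $x_0\le1$, which gives the estimate.
\end{proof}

\subsection{Insertion of blocks}

\begin{lemma}\label{lem-insert}
Let $\Phi^1,\dots,\Phi^I$ be blocks with fluxes $X^i$ and costs $c^i$. There is a constant $C_0$ such that for all $\Lambda,\theta>0$ one can find smooth maps
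\[
\Psi_\ell:(\R_+\times\R^d)\times M\times\R^I\to M,\qquad\ell>0\text{ small},
\]
each with bounded derivatives of all orders and with $\Psi_\ell(z,p,0)=p$, that have the following property.

Let $u$ be an $M$-valued It\^o wave. Let $\rho(z)\in[0,\Lambda]^I$ be adapted and smooth, with bounded derivatives, and zero for $|x|\ge\Lambda$. Put $u_\ell=\Psi_\ell(z,u,\rho)$. Then for every ball $B$, pathwise as $\ell\to0$,
\begin{align}
\|u_\ell-u\|_{L^2(B)}+\|Du_\ell-Du\|_{L^1(B)}&=o(1),\label{eq-i1}\\
\|Du_\ell-Du\|_{L^2(B)}^2&\le C_0\int_B\sum_i\rho_i\,dx+\theta+o(1),\label{eq-i2}\\
\Big\|\tau(u_\ell)-\tau(u)+\sum_i\rho_iX^i(u)\Big\|_{L^1(B)}&\le\int_B\sum_i\rho_ic^i(u)\,dx+\theta+o(1).\label{eq-i3}
\end{align}
The terms $o(1)$ are uniform on every set of times on which $(u,\partial_tu,\tau(u))$ is relatively compact in $\mathscr H_\loc\times L^1_\loc$. Finally, the diffusion $\sigma_\ell$ of $u_\ell$ satisfies $|\sigma_\ell-\sigma|\le C\omega_\ell|\sigma|$, where $C$ and the functions $\omega_\ell(x)\in[0,1]$ are deterministic, $C$ is independent of $\ell$, and $\omega_\ell\to0$ in $L^1_\loc$.
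\end{lemma}

\begin{proof}
\emph{Step 1: the maps.} Let $J$ be a large integer and $\eta=\Lambda/J$. For $1\le i\le I$ and $0\le j<J$ put $s_{ij}(\rho)=\chi(\rho_i/\eta-j)$. Then $s_{ij}=1$ if $j+1\le\rho_i/\eta$, $s_{ij}=0$ if $j\ge\rho_i/\eta$, and for each $i$ there is at most one other $j$. In particular,
\begin{equation}\label{eq-sij}
\Big|\eta\sum_js_{ij}-\rho_i\Big|\le\eta .
\end{equation}

Choose $a>0$ and points $y_{ij}\in\R^3/\mathbb Z^3$ that are centres of disjoint embedded balls of radius $2a$. Let $\vartheta\in C_c^\infty(B_{2a};[0,1])$ equal $1$ on $B_a$. The function $\beta=\delta_0-\Delta(\vartheta N)$ is smooth and has integral $1$. So, after extending $\beta$ periodically, there is a periodic $\psi$ with $\Delta\psi=\beta-1$.

Write $x=(x',x'')$ with $x'\in\R^3$, and put $\eps=\eta\ell^3$. The points $x_*\in\ell(y_{ij}+\mathbb Z^3)$ are called centres of type $(i,j)$. If $|x'-x_*|<2a\ell$ for such a centre, set
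\[
\tilde\Psi(z,p,\rho)=\Phi^i\Big(\frac t\eps,\frac{x'-x_*}\eps,\;p,\;s_{ij}(\rho)\,\vartheta\Big(\frac{x'-x_*}\ell\Big)\Big).
\]
Elsewhere set $\tilde\Psi=p$. Define
\[
\Psi_\ell=P(\tilde\Psi+V),\qquad V=\eta\ell^2\sum_{i,j}s_{ij}(\rho)\,\psi(x'/\ell-y_{ij})\,X^i(p).
\]

\emph{Step 2: pointwise bounds.} Constants $C$ are independent of $\ell$, while $C_0$ depends only on the blocks. Let $\mathsf d$ be the distance from $x'$ to the set of centres, and put
\[
\omega_\ell=\min(1,\eps/\mathsf d),\qquad\nu_\ell=\omega_\ell^2/\eps .
\]
Each centre contributes $O(\eps)$ to $\int\nu_\ell^2\,dx'$ and $O(\eps\ell)$ to $\int\nu_\ell\,dx'$. So $\nu_\ell$ is bounded in $L^2_\loc$ and tends to $0$ in $L^1_\loc$, hence weakly in $L^2_\loc$. Also $\omega_\ell\to0$ in $L^1_\loc$. By Definition \ref{def-block},
\begin{equation}\label{eq-ptw}
\|\Psi_\ell(z,\cdot)-p\|_{C^2_{p,\rho}}\le C\omega_\ell,\qquad\|D_z\Psi_\ell(z,\cdot)\|_{C^1_{p,\rho}}\le C\nu_\ell .
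\end{equation}
This proves \eqref{eq-i1} and the assertion about $\sigma_\ell$.

We next compute the tension for fixed $(p,\rho)$. On the tube $|x'-x_*|<a\ell$, the tension of $\tilde\Psi$ is
\[
\mathcal C=\eps^{-2}\,\tau\big(\Phi^i(\cdot,p,s_{ij})\big)\Big(\frac t\eps,\frac{x'-x_*}\eps\Big).
\]
We put $\mathcal C=0$ off these tubes. For $a\ell\le|x'-x_*|<2a\ell$ and small $\ell$,
\[
\tilde\Psi=\exp_p\Big(\eta\ell^2s_{ij}\,(\vartheta N)\Big(\frac{x'-x_*}\ell\Big)X^i(p)\Big),
\]
whose tension is $-\eta s_{ij}\beta((x'-x_*)/\ell)X^i(p)+O(\ell^2)$. The terms with $\beta$ are cancelled by $\Delta V$. Moreover $|V|\le C\ell^2$, $|D_zV|\le C\ell$ and $|\Box_z\tilde\Psi|\le C(1+\nu_\ell^2)$. Hence
\[
\tau_z\Psi_\ell=\mathcal C-\eta\sum_{i,j}s_{ij}X^i(p)+O\big(\omega_\ell+\ell\nu_\ell+\ell^2\nu_\ell^2\big).
\]
By \eqref{eq-ptw}, substituting $\rho=\rho(z)$ adds a term $O(\omega_\ell+\nu_\ell)$. The functions $\omega_\ell(|\tau(u)|+|Du|^2)$ and $\nu_\ell|Du|$ tend to $0$ in $L^1(B)$ with the stated uniformity. So \eqref{eq-comp} gives, in $L^1(B)$,
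\begin{equation}\label{eq-i4}
\tau(u_\ell)-\tau(u)+\eta\sum_{i,j}s_{ij}(\rho)X^i(u)=\mathcal C(z,u,\rho)+o(1).
\end{equation}
Similarly, up to $o(1)$ in $L^2(B)$, the difference $Du_\ell-Du$ equals $\eps^{-1}D_z\Phi^i$ on the tubes and $0$ off them.

\emph{Step 3: averaging.} Let $H(t,y,p,s)\ge0$, where $y\in\R^3$. Assume that $H$ and its Lipschitz constant in $(p,s)$ are $O((1+|y|)^{-4})$, and put $\bar H(p,s)=\sup_t\int H\,dy$. We claim that, with the sum over centres of type $(i,j)$,
\begin{multline}\label{eq-av}
\sum_{x_*}\int_{B\cap\{|x'-x_*|<a\ell\}}\eps^{-2}H\Big(\frac t\eps,\frac{x'-x_*}\eps,u,s_{ij}(\rho)\Big)dx\\
\le\eta\int_B\bar H(u,s_{ij}(\rho))\,dx+o(1).
\end{multline}
Extend $H$ to $p\in\R^n$ with bounds of the same form. If $u$ is Lipschitz in $x$, we may freeze $u$ and $\rho$ at $(x_*,x'')$ with a total error $O(\ell)$. The integral in $x'$ is then at most $\eps\bar H=\eta\ell^3\bar H$, and \eqref{eq-av} follows from the convergence of Riemann sums.

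For general $u$, note that $\nu_\ell\le|x'-x_*|^{-1}$ on each tube. Let $\bar v$ be the mean of a function $v$ over a cross-section of the tube. The Hardy and Poincar\'e inequalities on this three-dimensional ball give
\[
\int|v|^2\nu_\ell^2\,dx'\le2\int\frac{|v-\bar v|^2}{|x'-x_*|^2}\,dx'+C\ell^3|\bar v|^2\le C\int\big(|\nabla v|^2+|v|^2\big)\,dx' .
\]
Thus the two integral expressions in \eqref{eq-av} are Lipschitz functions of $u\in H^1(2B)$, uniformly in $\ell$ and $t$. By density, \eqref{eq-av} holds uniformly on compact subsets of $H^1(2B)$.

We apply \eqref{eq-av} to $H=|\tau(\Phi^i(\cdot,p,s))|$ and to $H=|D_z\Phi^i(\cdot,p,s)|^2$. In both cases $\bar H(p,0)=0$ and $\bar H\le C_0$, and in the first case $\bar H(p,1)=c^i(p)$. Sum over $(i,j)$ and use \eqref{eq-sij} and \eqref{eq-i4}. This gives \eqref{eq-i2} and \eqref{eq-i3} with $C_0\eta|B_\Lambda|$ in place of $\theta$, after enlarging $C_0$. It remains to take $J$ large.
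\end{proof}

\section{Construction of the blocks}\label{sec:blocks}

We first show that $Z(q)$ is attainable for $q$ near $q_0$. We then obtain all other vectors by addition and by transport along geodesics.

\subsection{A self-trapped pair of waves}

Two circularly polarised waves that travel in opposite directions can confine each other to a slab. The next lemma computes the mean force that they exert.

\begin{lemma}\label{lem-wall}
For $p$ in a neighbourhood of $q_0$ and small $\delta>0$ there are vectors $\xi_\delta(t,x_1,x_2,p)\in T_pM$, smooth in $(t,x_1,x_2,p)$, such that
\begin{equation}\label{eq-w1}
|\partial_{t,x_1,p}^{\,i}\partial_2^{\,j}\xi_\delta|\le C_{ij}\delta^{1+j}e^{-\delta|x_2|},\qquad|\Box\xi_\delta|\le C\delta^3e^{-\delta|x_2|},
\end{equation}
and, uniformly in $p$,
\begin{equation}\label{eq-w2}
\tau\big(\exp_p\xi_\delta(\cdot,p)\big)=-\delta^4\sech^4(\delta x_2)\,Z(p)+O\big(\delta^5e^{-\delta|x_2|}\big).
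\end{equation}
\end{lemma}

\begin{proof}
We use normal coordinates $w\in T_pM$. In them the metric is
\[
\langle v,v'\rangle-\tfrac13\Rm(v,w,w,v')+\mathsf c_w(v,v')+O(|w|^4),\qquad\mathsf c_w(v,v')=-\tfrac16(\nabla_w\Rm)(v,w,w,v').
\]
The Christoffel form is $\Gamma_w=\Gamma^1_w+\Gamma^2_w+O(|w|^3)$, where
\begin{align*}
\Gamma^1_w(v,v')&=\tfrac13\big(\Rm(w,v)v'+\Rm(w,v')v\big),\\
\langle\Gamma^2_w(v,v'),e\rangle&=\tfrac12\big(\partial_v\mathsf c_w(v',e)+\partial_{v'}\mathsf c_w(v,e)-\partial_e\mathsf c_w(v,v')\big),
\end{align*}
and the derivatives act on $w$.

Choose $k,l>0$ with $k^2-l^2=\delta^2$ and $k^2+l^2=\frac12$. Put
\[
\alpha=kx_1+lt,\qquad\beta=\varsigma(kx_1-lt),\qquad y=\delta x_2,\qquad\mathcal L=\partial_\alpha^2+\partial_\beta^2+\partial_y^2 .
\]
The tension of a map $w(\alpha,\beta,y)$ is
\begin{equation}\label{eq-w3}
\varsigma\big(w_{\alpha\beta}+\Gamma_w(w_\alpha,w_\beta)\big)+\delta^2\mathcal Lw+\delta^2\sum_{\nu\in\{\alpha,\beta,y\}}\Gamma_w(w_\nu,w_\nu).
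\end{equation}
We take
\[
\xi_\delta=w=\delta(a+b)+\delta^2(\tilde a+\tilde b)+\delta^3w_3+\delta^4w_4,
\]
where, with $A(y)=2\kappa^{-1/2}\sech y$,
\[
a=A\,(e_1\cos\alpha+e_2\sin\alpha),\qquad b=A\,(e_1\cos\beta+e_2\sin\beta).
\]
The second order terms are $\tilde a=\operatorname{Re}(U(y)e^{2i\alpha})$ and $\tilde b=\operatorname{Re}(U(y)e^{2i\beta})$, with a complex vector $U$ to be found. The terms $w_3,w_4$ will be trigonometric polynomials in $(\alpha,\beta)$.

Such a polynomial lies in the range of $\partial_\alpha\partial_\beta$ if its average over $\alpha$ and its average over $\beta$ both vanish. The expressions below are symmetric in $\alpha$ and $\beta$, so it suffices to consider the average $\langle\cdot\rangle_\beta$. The expansion of \eqref{eq-w3} starts at order $\delta^3$.

\emph{Order $\delta^3$.} The coefficient is
\[
\varsigma\partial_\alpha\partial_\beta w_3+\varsigma\Gamma^1_{a+b}(a_\alpha,b_\beta)+\mathcal L(a+b).
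\]
We have
\begin{equation}\label{eq-spin}
\langle b\otimes b_\beta\rangle_\beta=\langle a\otimes a_\alpha\rangle_\alpha=\tfrac12A^2(e_1\otimes e_2-e_2\otimes e_1).
\end{equation}
So, by the first Bianchi identity, for every $v$ independent of $\beta$,
\begin{equation}\label{eq-hol}
\langle\Gamma^1_{a+b}(v,b_\beta)\rangle_\beta=\tfrac13\big(\tfrac12A^2\mathcal Rv+A^2\mathcal Rv\big)=\tfrac12A^2\mathcal Rv .
\end{equation}
By \eqref{eq-crit}, $\mathcal Ra_\alpha=\varsigma\kappa a$. The $\beta$-average of the coefficient is therefore $(A''-A+\frac12\kappa A^3)\,a/A$, which is zero by the choice of $A$. Hence we can choose $w_3$ so that the coefficient vanishes.

\emph{Order $\delta^4$.} The coefficient is $\varsigma\partial_\alpha\partial_\beta w_4+\mathcal E$, where
\begin{multline*}
\mathcal E=\mathcal L(\tilde a+\tilde b)+\varsigma\Big(\Gamma^1_{\tilde a+\tilde b}(a_\alpha,b_\beta)+\Gamma^1_{a+b}(a_\alpha,\tilde b_\beta)\\
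+\Gamma^1_{a+b}(\tilde a_\alpha,b_\beta)+\Gamma^2_{a+b}(a_\alpha,b_\beta)\Big).
\end{multline*}
The first two terms in the bracket contain only odd frequencies in $\beta$, so their $\beta$-averages vanish. That of the third is $\frac12A^2\mathcal R\tilde a_\alpha$, by \eqref{eq-hol}. In the fourth, only the part that is linear in each of $a,a_\alpha,b,b_\beta$ has a nonzero $\beta$-average. This average has the frequencies $0$ and $\pm2$ in $\alpha$.

To find the frequency $0$, put $w_1=a+b$. The first two terms in the formula for $\langle\Gamma^2_{w_1}(a_\alpha,b_\beta),e\rangle$ are total derivatives in $\alpha$ and in $\beta$. The mean over $(\alpha,\beta)$ is therefore that of
\[
\tfrac1{12}\Big((\nabla_e\Rm)(a_\alpha,w_1,w_1,b_\beta)+(\nabla_{w_1}\Rm)(a_\alpha,e,w_1,b_\beta)+(\nabla_{w_1}\Rm)(a_\alpha,w_1,e,b_\beta)\Big).
\]
Let $k_e=(\nabla_e\Rm)(e_1,e_2,e_2,e_1)$. By \eqref{eq-spin}, the first term has mean $\frac64A^4k_e$. Each of the other two has mean
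\[
\tfrac34A^4\big((\nabla_{e_1}\Rm)(e_2,e,e_1,e_2)-(\nabla_{e_2}\Rm)(e_1,e,e_1,e_2)\big)=\tfrac34A^4k_e,
\]
by the second Bianchi identity. The total is $\frac14A^4k_e$. In view of \eqref{eq-crit}, there is a complex vector $V$, depending smoothly on $p$, such that
\[
\langle\mathcal E\rangle_\beta=\tfrac14A^4\nabla\kappa+\operatorname{Re}\Big(\big(U''-4U+i\varsigma A^2\mathcal RU+A^4V\big)e^{2i\alpha}\Big).
\]

We choose $U$ so that the last term vanishes. The operator $-\partial_y^2+4-6\sech^2y$ is nonnegative, since it annihilates the positive function $\sech^2y$. The matrix $i\varsigma A^2\mathcal R$ is Hermitian. By \textbf{M3}, for $p$ near $q_0$ its norm is at most $(6-c)\sech^2y$ with some $c>0$. So $-\partial_y^2+4-i\varsigma A^2\mathcal R$ is coercive on $H^1(\R)$, and there is a unique solution $U\in H^1(\R)$, smooth in $p$. Since $(4-\partial_y^2)U=O(e^{-2|y|})$, we have $U=O(e^{-|y|})$. The same argument applies to its derivatives.

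We can now choose $w_4$ so that the coefficient of $\delta^4$ equals $\frac14A^4\nabla\kappa=-Z\sech^4y$. All terms of $w$ are $O(e^{-|y|})$ together with their derivatives, so the rest of \eqref{eq-w3} is $O(\delta^5e^{-|y|})$. This proves \eqref{eq-w2}. The bounds \eqref{eq-w1} follow from the form of $w$ and from $\Box=\varsigma\partial_\alpha\partial_\beta+\delta^2\mathcal L$.
\end{proof}

\subsection{Cutting off the waves}

\begin{lemma}\label{lem-Z}
The vector $Z(q)$ is attainable for all $q$ near $q_0$.
\end{lemma}

\begin{proof}
Extend $Z$ and $\xi_\delta$ to all $p\in M$ by means of a cut-off function equal to $1$ near $q_0$. We confine the waves to a long ribbon. Put
\[
L_1=\delta^{-4},\qquad L_2=\delta^{-2},\qquad L_3=\delta^{-5/2},\qquad\vartheta(x)=\prod_{i=1}^3\chi\big(1+\delta(L_i-|x_i|)\big).
\]
Let $\rho=\delta^4\sech^4(\delta x_2)\,\vartheta$ and $\phi=N*\rho$. The mass $\mathfrak m=\int\rho\,dx$ is comparable to $\delta^3L_1L_3$.

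We have $\rho\le\delta^4$ and $\int\sup_{x_1,x_3}\rho\,dx_2\le C\delta^3$. Integrating $|x|^{-1}$ and $|x|^{-2}$ over the ribbon therefore gives
\begin{equation}\label{eq-phi}
|\phi|\le C\delta^3L_3\log\tfrac1\delta=C\delta^{1/2}\log\tfrac1\delta,\qquad|\nabla\phi|\le C\delta^3\log\tfrac1\delta .
\end{equation}
Both $-N$ and $\rho$ are even in $x_1$ and nonincreasing in $|x_1|$, and convolution preserves this property. Hence, for small $\delta$,
\begin{equation}\label{eq-phi1}
\int_\R|\partial_1\phi|\,dx_1\le2\sup|\phi|\le1 .
\end{equation}

Put $\Xi(z,p)=\exp_p(\vartheta(x)\xi_\delta(z,p))$, $\bar u=\exp_q(\phi Z(q))$ and $w=\Xi(z,\bar u)$. By \eqref{eq-phi}, $\bar u$ stays near $q$. Since $\Delta\phi=\rho$, we have $\tau(\bar u)=\rho Z(\bar u)+O(\rho|\phi|)$. Off the support of $\vartheta$ we have $\tau(w)=0$. On it, \eqref{eq-comp} and \eqref{eq-w1} give
\begin{multline*}
|\tau(w)|\le|(\tau_z\Xi)(z,\bar u)+\rho Z(\bar u)|+C\rho\,(\delta+|\phi|)\\
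+Ce^{-\delta|x_2|}\big(\delta|\partial_1\phi|+\delta^2|\nabla\phi|+\delta|\nabla\phi|^2\big).
\end{multline*}

We estimate the first term by Lemma \ref{lem-wall}, noting that each derivative of $\vartheta$ yields a factor $\delta$. This term is at most $Ce^{-\delta|x_2|}$ times
\begin{itemize}
\item $\delta^5$, where $|x_i|<L_i$ for all $i$;
\item $\delta^3$, where $|x_1|<L_1$;
\item $\delta^2$, everywhere.
\end{itemize}
The regions where $0<\vartheta<1$ have width at most $1/\delta$, and the contribution of $|x_2|\ge L_2$ is exponentially small. So the integral of the first term is at most
\[
C(\delta^4L_1L_3+\delta L_1+L_3)\le C\mathfrak m\,\delta^{1/2}.
\]
By \eqref{eq-phi} and \eqref{eq-phi1}, the integrals of the other two terms are at most $C\mathfrak m\,\delta^{1/2}\log\frac1\delta$ and $C(L_3+\delta^4L_1L_3\log\frac1\delta)$. Altogether,
\[
\sup_t\int|\tau(w)|\,dx\le C\mathfrak m\,\delta^{1/2}\log\tfrac1\delta .
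\]

For large $|x|$ the function $\phi-\mathfrak mN$ is harmonic and $O(|x|^{-2})$. Replace $\phi$ by
\[
\tilde\phi=\phi+\chi(|x|/R-1)(\mathfrak mN-\phi).
\]
For fixed $\delta$ this adds $O(1/R)$ to the last integral. Then
\[
\Phi(z,p,s)=\exp_{p'}\big(s\vartheta\,\xi_\delta(z,p')\big),\qquad p'=\exp_p\big(s\tilde\phi Z(p)\big),
\]
is a block with flux $\mathfrak mZ$. For large $R$ its cost at $q$ is at most $C\mathfrak m\,\delta^{1/2}\log\frac1\delta$. Rescale it by $\lambda=1/\mathfrak m$ and let $\delta\to0$.
\end{proof}

\subsection{Transport along geodesics}

\begin{lemma}\label{lem-flow}
If $a_1,a_2\in T_qM$ are attainable and $L\ge0$, then $\varphi_L(a_1+a_2)$ is attainable.
\end{lemma}

\begin{proof}
Let $\gamma(s)=\exp_q(s(a_1+a_2))$ and $\theta>0$. By the hypothesis and by continuity, there are two blocks and a number $s_0>0$ such that
\[
\big|(X^1+X^2)(\gamma(s))-\dot\gamma(s)\big|+(c^1+c^2)(\gamma(s))<\theta\qquad\text{for }|s|\le s_0 .
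\]
Let $\rho\in C_c^\infty(\R^3)$ be radial, nonnegative and of integral $1$, with support in a thin shell around the sphere $\{N=-L-s_0/2\}$. Put $\phi=N*\rho$. Then $\phi=N$ for large $|x|$, and $|L+\phi|\le s_0$ on the support of $\rho$ if the shell is thin enough. The static map $\bar u=\gamma(L+\phi)$ has tension $\rho\,\dot\gamma(L+\phi)$.

Apply Lemma \ref{lem-insert}, with $d=3$, to $\bar u$ and the densities $(\rho,\rho)$. As $\bar u$ is static, \eqref{eq-i3} holds uniformly in $t\ge0$. So $\sup_t\int|\tau(\bar u_\ell)|\,dx<3\theta$ for small $\ell$. Choose a smooth vector field $X$ with $X(\gamma(L))=\dot\gamma(L)$. Then
\[
\Phi(z,p,s)=\Psi_\ell\big(z,\exp_p(s\phi X(p)),(s\rho,s\rho)\big)
\]
is a block with flux $X$, and its cost at $\gamma(L)$ is less than $3\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-att}]
By Lemma \ref{lem-flow}, the attainable vectors form a convex cone in each tangent space, and $\varphi_s$ maps attainable vectors to attainable vectors for $s\ge0$. Let $\mathcal O$ be the interior in $TM$ of the set of attainable vectors, and put $\mathcal O^*=\bigcup_{s\in\R}\varphi_s\mathcal O$. A subscript $p$ denotes the fibre over $p$.

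Say that a subset of $T_pM$ \emph{spans positively} if the convex cone that it generates is $T_pM$. Such a set contains a finite subset which spans positively and continues to do so after small perturbations. Let $\mathcal U$ be the set of $p$ for which $\mathcal O_p$ spans positively. Then $\mathcal U$ is open, and $T_pM\subset\mathcal O$ for $p\in\mathcal U$. We have to show that $\mathcal U=M$.

\emph{Step 1.} For $s\ge0$ we have $\varphi_s\mathcal O\subset\mathcal O$. The geodesic flow preserves the Liouville measure, which is finite on each invariant set $\{|v|\le R\}$. Hence $\mathcal O^*\setminus\mathcal O$ is a null set. By Fubini's theorem, $\mathcal O_p$ is dense in the open set $\mathcal O_p^*$ for almost every $p$. Therefore
\begin{equation}\label{eq-ae}
\text{almost every $p$ for which $\mathcal O_p^*$ spans positively belongs to $\mathcal U$.}
\end{equation}

\emph{Step 2: $\mathcal U$ is not empty.} We have $Z(q_0)=0$. By \textbf{M1} and \textbf{M2}, $H=\nabla Z(q_0)$ is symmetric, with distinct positive eigenvalues $h_1,\dots,h_m$. Use normal coordinates $x$ at $q_0$ in which $H$ is diagonal.

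If $s$ is none of the numbers $-1/h_i$, the map $E_s(q)=\exp_q(sZ(q))$ is a diffeomorphism near $q_0$, with differential $I+sH$ at $q_0$. The vector field $Y_s(p)=\varphi_s(Z(E_s^{-1}p))$ has the expansion
\[
Y_s(x)=\Big(\frac{x_i}{s+1/h_i}\Big)_{i=1}^m+O(|x|^2).
\]
For $s\ge0$ its values near $q_0$ are attainable, by Lemmas \ref{lem-Z} and \ref{lem-flow}. By Cauchy's determinant formula,
\[
\det(Y_0,\dots,Y_{m-1})=c\,x_1\cdots x_m+O(|x|^{m+1}),\qquad c\ne0 .
\]
Let $\mathcal D$ be the open set of points near $q_0$ where this determinant is nonzero. Over $\mathcal D$, all combinations of $Y_0=Z,Y_1,\dots,Y_{m-1}$ with positive coefficients lie in $\mathcal O$. In particular, so does $Z_\eps=Z+\eps\sum_{j=0}^{m-1}Y_j$ for $\eps>0$.

As $s$ tends to $-1/h_i$ from the right or from the left, the direction of the vector $((s+1/h_k)^{-1})_{k=1}^m$ tends to plus or minus the $i$-th coordinate direction. So there is a finite set $\Sigma$ of values of $s$ for which these vectors span positively. Let $p$ have coordinates $(\lambda,\dots,\lambda)$, with $\lambda>0$ small. Then the vectors $Y_s(p)$, $s\in\Sigma$, span positively. The points $E_s^{-1}p$ have coordinates $\lambda/(1+sh_i)+O(\lambda^2)$, so they lie in $\mathcal D$.

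By the implicit function theorem, for $s\in\Sigma$ and small $\eps>0$ there is $q_\eps\in\mathcal D$ with $\exp_{q_\eps}(sZ_\eps(q_\eps))=p$, and $q_\eps\to E_s^{-1}p$ as $\eps\to0$. The vectors $\varphi_s(Z_\eps(q_\eps))$ belong to $\mathcal O_p^*$ and converge to $Y_s(p)$. Hence $\mathcal O_p^*$ spans positively. As $\mathcal O^*$ is open, the same holds at all points near $p$, and \eqref{eq-ae} shows that $\mathcal U\ne\emptyset$.

\emph{Step 3: $\mathcal U=M$.} For every $p\in M$ there is $v\in T_pM$ with $\exp_pv\in\mathcal U$. Then $\varphi_1v$ and $\varphi_{-1}(-v)$ lie in $\mathcal O$. So the open set $\mathcal O_p^*$ contains $v$ and $-v$, and hence spans positively. By \eqref{eq-ae}, $\mathcal U$ has full measure.

Suppose that $p\notin\mathcal U$. Then some open half-space of $T_pM$, bounded by a hyperplane through $0$, does not meet $\mathcal O_p$. For $v$ in this half-space we have $\varphi_{-1}v\notin\mathcal O$, and so $\exp_p(-v)\notin\mathcal U$. Thus $M\setminus\mathcal U$ has interior points, which is a contradiction.
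\end{proof}

\section{Proof of the main result}\label{sec:proof}

By Proposition \ref{prop-att} and compactness, there are blocks $\Phi^1,\dots,\Phi^I$ such that the open sets
\[
\big\{(p,a):\ c^i(p)+|X^i(p)-a|<\tfrac14\big\}
\]
cover the unit tangent bundle. Take a continuous partition of unity $\lambda=(\lambda_i)$ subordinate to this cover, and extend it to $TM$ so that it is positively homogeneous of degree one in $a$. Then, for all $(p,a)\in TM$,
\begin{equation}\label{eq-part}
\sum_i\lambda_i=|a|,\qquad\Big|a-\sum_i\lambda_iX^i(p)\Big|+\sum_i\lambda_ic^i(p)\le\tfrac14|a| .
\end{equation}
These blocks are fixed from now on, and $C_0$ is the corresponding constant of Lemma \ref{lem-insert}.

\begin{proof}[Proof of Proposition \ref{prop-step}]
The process $\rho^*=\lambda(u,F(u))$ is adapted, has paths in $\mathbb L^1$ and vanishes at $t=0$. Set it equal to zero outside $[0,R_*+1]\times B_{R_*+1}$, truncate its components at a large level $\Lambda\ge R_*+2$, and convolve it with a narrow space-time mollifier supported in $\{t>0\}$. The result $\rho$ is adapted, vanishes near $t=0$ and satisfies the hypotheses of Lemma \ref{lem-insert}. Given $\theta'>0$, we can arrange that
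\[
[\rho-\rho^*]_{1,R_*}\le\theta'
\]
on an event $\Omega'$ of probability at least $1-\theta'$.

Let $u_\ell$ be given by Lemma \ref{lem-insert}, with $\theta'$ in place of $\theta$ and with $\ell\to0$ along a sequence. Each $u_\ell$ equals $u$ near $t=0$, so it is admissible. The diffusions $\sigma_\ell$ are uniformly bounded. By \eqref{eq-i1} and the bound on $\sigma_\ell-\sigma$, almost surely $G(u_\ell)\to0$ in $\mathbb L^1$. These errors are uniformly bounded, so they also tend to $0$ in $\mathbb L^2$. By \eqref{eq-i2} and \eqref{eq-i3}, the quantities $[Du_\ell]_{2,R_*+1}$ and $[b_\ell]_{1,R_*+1}$ are bounded in probability.

Choose $\eta_\ell\to0$ so slowly that $\mathbb P([G(u_\ell)]_{2,R_*+1}>\eta_\ell)\to0$. Let $\tilde u_\ell$ be given by Lemma \ref{lem-noise} for $u_\ell$ and $\eta_\ell$. Then $\tilde u_\ell$ is admissible, $G(\tilde u_\ell)=0$ and $|\tilde u_\ell-u_\ell|\le C\eta_\ell$. We apply the estimate of that lemma up to the first time at which one of its hypotheses fails, and then let the level in \eqref{eq-stop} tend to infinity. Since $\tau(u)=P'(u)b$, this shows that
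\[
[D\tilde u_\ell-Du_\ell]_{2,R_*}+[\tau(\tilde u_\ell)-\tau(u_\ell)]_{1,R_*}\to0\quad\text{in probability}.
\]
Together with \eqref{eq-i1}, it follows that $[f(\tilde u_\ell,D\tilde u_\ell)-f(u,Du)]_{1,R_*}\to0$ in probability. Hence, up to a term that tends to $0$ in the same sense,
\[
F(\tilde u_\ell)=\Big(F(u)-\sum_i\rho_iX^i(u)\Big)+\Big(\tau(u_\ell)-\tau(u)+\sum_i\rho_iX^i(u)\Big).
\]
By \eqref{eq-i1}--\eqref{eq-i3} and \eqref{eq-part}, on $\Omega'$ and for $R=1,\dots,R_*$,
\begin{align*}
[F(\tilde u_\ell)]_{1,R}&\le\tfrac14[F(u)]_{1,R}+C\theta'+o(1),\\
[\tilde u_\ell-u]_{2,R}^2+[D\tilde u_\ell-Du]_{2,R}^2&\le C_0[F(u)]_{1,R}+C\theta'+o(1).
\end{align*}
Here $C$ depends only on the blocks, and $o(1)$ is meant in probability. We take first $\theta'$ and then $\ell$ small, and put $u'=\tilde u_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The assertion about metrics is Proposition \ref{prop-generic}. Lemmas \ref{lem-first} and \ref{lem-noise} give an admissible $u^1$ with $G(u^1)=0$. Obtain $u^{k+1}$ from $u^k$ by Proposition \ref{prop-step}, with $R_*=k$ and $\theta=4^{-k}$.

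By the Borel--Cantelli lemma, almost surely the inequalities of that proposition hold for all large $k$. So, almost surely, $[F(u^k)]_{1,R}=O(k4^{-k})$ for every $R$, and
\[
\sum_k\big([u^{k+1}-u^k]_{2,R}+[Du^{k+1}-Du^k]_{2,R}\big)<\infty .
\]
Thus $u^k$ converges almost surely in $\mathbb X$ to an adapted $M$-valued process $u$ satisfying \eqref{eq1i}. The drift of $u^k$ is
\[
\mathbf S_{u^k}[Du^k]-f(u^k,Du^k)+F(u^k),
\]
and it converges in $\mathbb L^1$ to $\mathbf S_u[Du]-f(u,Du)$. The diffusion $g(u^k,Du^k)$ converges in $\mathbb L^2$ to $g(u,Du)$, so the stochastic integrals converge in probability. Hence $u$ is a weak solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-det}]
Now $F=\tau$ and $G=0$ at every stage, so Lemma \ref{lem-noise} is not needed. Since $u_\ell=u$ off the support of $\rho$, the estimates \eqref{eq-i1}--\eqref{eq-i3} hold with $B=\R^d$.

(i) We may assume that $E>0$. Let $u^0$ be given by Lemma \ref{lem-first}, and put $\chi_k(t)=\chi(k-t)$. At step $k$ we use Lemma \ref{lem-insert} with $\theta=4^{-k}E$ and a compactly supported $\rho$ that vanishes near $t=0$ and is within $\theta$ of $\chi_k\lambda(u^k,\tau(u^k))$ in $L^\infty(\R_+;L^1)$. Put $m_k(t)=\|\tau(u^k)(t)\|_{L^1}$. For small $\ell$ we obtain, for all $t$,
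\begin{align*}
m_{k+1}&\le(1-\tfrac34\chi_k)\,m_k+C4^{-k}E,\\
\|Du^{k+1}-Du^k\|_{L^2}^2&\le C_0\chi_km_k+C4^{-k}E .
\end{align*}
We have $m_0\le CE$, $\chi_k(t)=0$ for $k\le t$, and $\chi_k(t)=1$ for $k\ge t+1$. Hence $m_k(t)\le CE\,2^{t-k}$ for $k\ge t$, and
\[
\sum_k\|Du^{k+1}(t)-Du^k(t)\|_{L^2}\le C\sqrt E .
\]
The series converges locally uniformly in $t$. The limit of $u^k$ is the required solution.

(ii) Fix $\eps>0$ and start from $u^0=\bar u$. If $\tau(u^k)$ has compact support in $Q$, we can choose $\rho\in C_c^\infty(Q)$ within $4^{-k}$ of $\lambda(u^k,\tau(u^k))$ in $L^\infty(\R_+;L^1)$. Then $\tau(u^{k+1})$ again has compact support in $Q$. The two inequalities above hold with $\chi_k=1$ and $E=1$. By \eqref{eq-i1} we may also require that $\sup_t\|u^{k+1}-u^k\|_{L^2}\le2^{-k}\eps$. The limit is a weak solution that equals $\bar u$ outside $Q$ and is within $2\eps$ of $\bar u$ in $L^\infty(\R_+;L^2)$. Its energy is bounded independently of $\eps$.
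\end{proof}

\appendix

\section{An analytic lemma}

Let $\dot H^1\subset L^{2d/(d-2)}$ be the completion of $C_c^\infty(\R^d;\R^n)$ in the norm $\|\nabla\cdot\|_{L^2}$.

\begin{lemma}\label{lem-dec}
For $v\in H^1_\loc$ and $r>0$ there is $w\in H^1_\loc$ such that $|w-v|\le r$ almost everywhere and $\Delta w\in L^1_\loc$. If $\nabla v\in L^2$, then $w$ can be chosen so that
\[
\|\nabla w\|_{L^2}^2+r\|\Delta w\|_{L^1}\le C\|\nabla v\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Let first $v\in C_c^\infty$. Let $w$ be the element of least norm in the closed convex set $\{w\in\dot H^1:|w-v|\le r/2\}$. Then $\|\nabla w\|_{L^2}\le\|\nabla v\|_{L^2}$. If $\psi\in C_c^\infty$ and $|\psi|\le r/2$, then $v+\psi$ lies in this set, and therefore
\[
\langle\Delta w,\psi\rangle\le\langle\nabla w,\nabla v-\nabla w\rangle\le\tfrac14\|\nabla v\|_{L^2}^2 .
\]
So $\Delta w$ is a measure of total variation at most $\|\nabla v\|_{L^2}^2/(2r)$. As $v$ is uniformly continuous, a fine mollification of $w$ has the required properties.

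In general there is a smooth $v^0$ with $v-v^0\in\dot H^1$, by the Meyers--Serrin argument. If $\nabla v\in L^2$, we may take $v^0$ constant, because $d\ge3$. Write $v-v^0=\sum_{j\ge1}v^j$ with $v^j\in C_c^\infty$ and $\|\nabla v^j\|_{L^2}\le C4^{-j}\|\nabla(v-v^0)\|_{L^2}$. Let $w^j$ be given by the first part for $v^j$ and $2^{-j}r$, and put $w=v^0+\sum_{j\ge1}w^j$.
\end{proof}

\end{document}
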